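\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Osf}{\mathsf{O}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\Usf}{\mathsf{U}}
\newcommand{\Esf}{\mathsf{E}}
\newcommand{\Fsf}{\mathsf{F}}
\newcommand{\Hsf}{\mathsf{H}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\sL}{\mathfrak{s}}
\newcommand{\gL}{\mathfrak{g}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
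\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Borel Anosov free products]{Total positivity and Borel Anosov free products in dimension $8r-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $d\equiv 7 \pmod 8$, then the free product of any closed orientable hyperbolic surface group with $\Zb$ admits a Zariski dense Borel Anosov representation into $\SL(d,\Rb)$. Hence Sambarino's question, which asks whether Borel Anosov subgroups of $\SL(d,\Rb)$ are virtually free or surface groups, has a negative answer throughout one of the three congruence classes left open by Dey. We also obtain examples in the split groups $\SO_0(4r,4r-1)$ and $\SO_0(4r,4r)$ for every $r\ge 1$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

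\section{Introduction}

In this paper we construct Borel Anosov subgroups of $\SL(d,\Rb)$ which are neither virtually free nor virtually surface groups, in every dimension $d\equiv 7\pmod 8$. A representation is \emph{Borel Anosov} if it is $P_j$-Anosov for all $1\le j\le d-1$. The basic examples are Schottky representations of free groups and Hitchin representations of surface groups \cite{labourie}.

Our motivation is a question of Sambarino, recorded by Canary and Tsouvalas \cite{CT}: must a torsion-free hyperbolic group with a Borel Anosov representation into $\SL(d,\Rb)$ be a free group or a surface group? The answer is yes if $d=3,4$, by Canary--Tsouvalas \cite{CT}, and if $d\equiv2\pmod 4$, by Tsouvalas \cite{tsouvalas}. Dey \cite{dey} proved that it is yes whenever $d\ne5$ and $d\not\equiv0,\pm1\pmod 8$, and Dey--Greenberg--Riestenberg \cite{DGR} proved the analogous statement for $\mathsf{Sp}(2n,\Rb)$. The last two arguments show that a transverse circle of flags cannot be enlarged. Evans and Riestenberg \cite{ER} found transverse spheres of higher dimension in certain full flag manifolds, so this obstruction is sometimes absent. However, the existence of a transverse sphere does not by itself produce a group.

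\medskip

We now state our results. Throughout, $\Sigma$ is a closed orientable surface of genus at least two and $r\ge1$ is an integer.

\begin{theorem}\label{thm: free product}
If $\Gsf$ is $\SL(8r-1,\Rb)$ or $\SO_0(4r,4r-1)$, then $\pi_1(\Sigma)*\Zb$ admits a faithful Borel Anosov representation into $\Gsf$ with Zariski dense image.
\end{theorem}

The group $\pi_1(\Sigma)*\Zb$ is torsion-free and hyperbolic. It contains a closed surface group and has infinitely many ends, so it is neither virtually free nor virtually a surface group. The inclusion $\SO_0(4r,4r-1)\subset\SO_0(4r,4r)$ sends regular directions to regular directions, so we also obtain Borel Anosov representations into $\SO_0(4r,4r)$. We do not decide the cases $d\equiv0,1\pmod 8$, nor whether there are one-ended examples.

We deduce Theorem \ref{thm: free product} from a combination theorem of Dey and Kapovich \cite{DK} and the following result.

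\begin{theorem}\label{thm: surface}
There exist a Borel Anosov representation $\rho:\pi_1(\Sigma)\to\SO_0(4r,4r-1)$ and an isotropic flag which is transverse to every flag in the limit set of $\rho$.
\end{theorem}

Two ideas in the proof resemble ones used by Canary, Zhang and Zimmer \cite{CZZ} in their study of cusped Hitchin representations. The first is to compare the flow on the flat bundle with a model coming from a representation of $\SL(2,\Rb)$, and to control the difference by a contraction argument. The second is that total positivity forces Borel Anosov dynamics. Our model is the sum of $2r$ copies of the adjoint representation and $2r-1$ trivial representations. It has only three weights, so it is far from Borel Anosov, and we look for positivity \emph{inside} its weight spaces after deforming it.

The first order term of such a deformation changes sign along the geodesic flow, so it cannot separate eigenvalues. We arrange that it is tangent to the boundary of a cone, while the much smaller second order term points inward because length is convex along Weil--Petersson geodesics. In the top weight space this produces a totally positive flow. In the zero weight space it only treats $7$-dimensional blocks, and a sum of $r$ blocks still has a repeated eigenvalue when $r\ge2$. Our key idea for passing to arbitrary $r$ is an inequality between the Margulis invariants of different blocks, see Proposition \ref{prop: block}. Although we have no sign for a single one of these invariants, a suitable difference of two is positive. A form of the inequality survives when blocks are joined, which allows an induction.

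\subsection*{Comparison to other results:} Yao and Zhang \cite{YZ} used a positive second variation, along a slice of Bronstein and Davalo \cite{BD}, to construct non-Hitchin Borel Anosov surface groups in $\SL(3k,\Rb)$. Their models have odd weights, and the first variation vanishes. We cannot use odd weights, since they make some tautological bundle non-orientable over the limit curve, which rules out a transverse flag. The convexity we use is due to Wolpert \cite{wolpert}, in the form given by Wolf \cite{wolf}. We follow Goldman--Labourie--Margulis \cite{GLM} in viewing Margulis invariants as functions of invariant measures. In Section \ref{sec: flags} we use the convexity of negative limit sets, as in Danciger--Gu\'eritaud--Kassel \cite{DGK}, and our model flag there is suggested by the transverse $3$-spheres of \cite{ER}.

\section{Preliminaries}

In this section, we fix notation and collect the facts about dominated splittings that we need.

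\subsection{Anosov representations}
We refer to \cite{labourie,GW,KLP,BPS} for background. Let $\Gamma\subset\PSL(2,\Rb)$ be a cocompact torsion-free group. A $P_j$-Anosov representation of $\Gamma$ has a continuous limit map $\xi^j$ from $\partial\mathbb H^2$ to the Grassmannian of $j$-planes. These maps are transverse and strongly dynamics preserving, the Anosov condition is open, and the limit maps vary continuously, see also \cite[Theorems 1.1 and 1.3]{CZZ}.

Suppose that $V$ carries a form $\ip{\cdot,\cdot}$ of signature $(n+1,n)$. Two isotropic $j$-planes are \emph{transverse} if the form pairs them non-degenerately. Two isotropic flags $G^1\subset\dots\subset G^n$ are transverse if they are transverse at each level. Adding orthogonal complements then gives transverse full flags. A representation into $\SO_0(V)$ is Borel Anosov, in $\SO_0(V)$ or equivalently in $\SL(V)$, if and only if it is $P_j$-Anosov for $1\le j\le n$. Its limit planes $\xi^j$ are then isotropic for $j\le n$.

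\subsection{Linear flows}
Let $\sL=\mathfrak{sl}(2,\Rb)$, with standard basis $\Esf,\Hsf,\Fsf$ and the form $(y,y')=\frac12\tr(yy')$ of signature $(2,1)$. Let $\Usf=\Gamma\backslash\PSL(2,\Rb)$, and let $D$ denote differentiation along the (reversed) geodesic flow $x\mapsto x\exp(-\tau\Hsf/2)$. For $x\in\PSL(2,\Rb)$ we write $x^+=x(\infty)\in\partial\mathbb H^2$. A function $f$ is of class $C^1$ if $f$ and $Df$ are continuous. The letter $\mu$ always denotes a flow-invariant probability measure on $\Usf$, and $\overline f=\int f\,d\mu$. Notice that $\overline{Df}=0$.

A \emph{generator} is a continuous map $a:\Usf\to\mathrm{End}(V)$. It defines the linear flow $Dy=ay$, and a section which satisfies this equation is \emph{parallel}. The \emph{exponent} of an invariant line bundle is the $\mu$-average of its growth rate. A continuous invariant splitting $\Ec_1\oplus\dots\oplus\Ec_m$ is \emph{dominated} if the flow uniformly contracts $\Hom(\Ec_i,\Ec_j)$ whenever $i<j$.

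A \emph{frame} for $\rho:\Gamma\to\SO(V)$ is a $C^1$ map $\Phi:\PSL(2,\Rb)\to\SO(V)$ with $\Phi(\gamma x)=\rho(\gamma)\Phi(x)$. Its generator is $a=-\Phi^{-1}D\Phi$. Replacing $\Phi$ by $\Phi g$, where $g:\Usf\to\SO(V)$, replaces $a$ by $g^{-1}ag-g^{-1}Dg$. We use the following standard facts.

\begin{enumerate}
\item[(F1)] The representation $\rho$ is $P_j$-Anosov if and only if $a$ has a dominated splitting $\Ec\oplus\Ec'$ with $\Ec$ of rank $j$. In this case $\xi^j(x^+)=\Phi(x)\Ec(x)$, see \cite{BPS}.
\item[(F2)] If, for some $T$, every time $T$ map of the linear flow has positive $j\times j$ minors, then there is a dominated splitting $\Ec\oplus\Ec'$ in which $\Ec$ has rank $j$ and positive Pl\"ucker coordinates, see \cite{BG}. Applying this in $\sL\cong\mathfrak{so}(2,1)$, we see that a flow in $\mathfrak{so}(2,1)$ which points strictly into a closed arc of null lines has a dominated splitting into three lines. The first lies in the interior of the arc and the last lies outside it.
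\item[(F3)] If $f:\Usf\to\Rb^m$ is continuous and an open set contains $\overline f$ for every $\mu$, then some function $f-Dg$ takes values in that open set. (Take a long time average of $f$.) In particular, one invariant line bundle dominates another if its exponent is larger for every $\mu$.
\end{enumerate}

\subsection{Deforming a dominated splitting}
The next lemma is analogous to the contraction argument in the proof of \cite[Theorem 1.3]{CZZ}.

\begin{lemma}\label{lem: diagonalize}
Suppose that $a:\Usf\to\mathfrak{so}(V)$ has a dominated splitting $\Ec_1\oplus\dots\oplus\Ec_m$, where $\Ec_i\perp\Ec_j$ unless $i+j=m+1$. For a small continuous $c:\Usf\to\mathfrak{so}(V)$, write $c=c^0+c^1$ for its block diagonal and off-diagonal parts. There is a unique small off-diagonal $C^1$ map $Z:\Usf\to\mathfrak{so}(V)$ so that the change of frame $e^Z$ takes $a+c$ to $a+c'$ with $c'$ block diagonal. Moreover, $Z$ and $c'$ depend smoothly on $c$, and
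$$Z=O(\|c^1\|),\qquad c'=c+O(\|c^1\|),\qquad c'=c^0+O(\|c\|^2).$$
\end{lemma}

\begin{proof}
We must make the off-diagonal part of $e^{-Z}(a+c)e^Z-e^{-Z}De^Z-a$ vanish. At $c=0$ and $Z=0$, the derivative of this expression in $Z$ is $[a,Z]-DZ$. This operator preserves each $\Hom(\Ec_i,\Ec_j)$. If $i\ne j$, that bundle is uniformly contracted or expanded, so integration over a half-line inverts the operator as a map from $C^1$ to $C^0$. The implicit function theorem gives $Z$. The estimates follow, since $Z=0$ whenever $c^1=0$.
\end{proof}

\section{Deformations of a Fuchsian representation with multiplicities}

In this section, we describe the representations which we study. Let $k=2r$, and give $\Rb^k$ and $\Rb^{k-1}$ orthonormal bases $u_1,\dots,u_k$ and $v_1,\dots,v_{k-1}$. Let
$$V=(\sL\otimes\Rb^k)\oplus\Rb^{k-1},$$
with the tensor product form on the first summand and the negative of the Euclidean form on the second. The signature is $(4r,4r-1)$. The representation $\iota=(\Ad\otimes 1)\oplus1$ of $\PGL(2,\Rb)$ commutes with $\Osf(k)\times\Osf(k-1)$, and has weight spaces
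$$W_+=\Esf\otimes\Rb^k\cong\Rb^k,\qquad W_0=(\Hsf\otimes\Rb^k)\oplus\Rb^{k-1}\cong\Rb^{k,k-1},\qquad W_-=\Fsf\otimes\Rb^k.$$
We consider pairs $X=(S,B)$, where $S$ is a symmetric $k\times k$ matrix and $B$ is a $k\times(k-1)$ matrix.

\begin{proposition}[see Appendix \ref{app}]\label{prop: family}
There exist a Fuchsian group $\Gamma\cong\pi_1(\Sigma)$ and continuous functions $M,P:\Usf\to\Rb$, where $P>0$ and the integrals of $M$ over periodic orbits take both signs, with the following property. For $X$ near $0$ there are representations $\rho_X:\Gamma\to\SO_0(V)$ and frames $\Phi_X$, with generators $a_X$, so that:
\begin{enumerate}
\item $\rho_X$, $\Phi_X$ and $a_X$ depend smoothly and $\Osf(k)\times\Osf(k-1)$-equivariantly on $X$, and $\rho_0$ and $\Phi_0$ are restrictions of $\iota$.
\item $a_X$ preserves $W_+$, $W_0$ and $W_-$.
\item $a_X|_{W_+}=1+MS+P(S^2+BB^T)+O(|X|^3)$.
\item $a_X|_{W_0}=\begin{pmatrix}0&\hat B\\ \hat B^T&0\end{pmatrix}+O(|X|^3)$, where $\hat B=MB+2PSB$.
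\end{enumerate}
\end{proposition}

The splitting $W_+\oplus W_0\oplus W_-$ is dominated for small $X$, so it remains to split $W_+$ and $W_0$.

\subsection{Chains}
From now on,
$$S=\diag(s_1,-s_1,\dots,s_r,-s_r)\qquad\text{and}\qquad Bv_m=p_mu_m+q_mu_{m+1}.$$
We regard $u_1,v_1,u_2,\dots,v_{k-1},u_k$ as the vertices of a path whose edges have labels $p_1,q_1,p_2,\dots,q_{k-1}$.

\begin{lemma}\label{lem: parity}
The matrix entry of $a_X|_{W_+}$ or $a_X|_{W_0}$ joining two vertices is odd in each label between them and even in the other labels. Hence it is the product of the labels between them and a smooth function of $X$. The same holds for the error terms in Proposition \ref{prop: family}. If a label vanishes, then $\rho_X$, $\Phi_X$ and $a_X$ preserve the two summands of $V$ on either side of that edge.
\end{lemma}

\begin{proof}
Apply equivariance to the element of $\Osf(k)\times\Osf(k-1)$ which is $1$ on one side of an edge and $-1$ on the other. It changes the sign of that label and fixes $S$ and all other labels.
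\end{proof}

For small $\epsilon>0$ and $1\le i\le r$, we set
$$s_i=\epsilon^{10r-i},\qquad b_i=\epsilon^{6r+2i},\qquad p_{2i-1}=q_{2i-1}=b_i/\sqrt2.$$
These exponents are chosen so that, whenever $i<j$, each of
\begin{equation}\label{eqn: scales}
\frac{b_1^2}{s_1},\qquad\frac{b_1^3}{b_r^2},\qquad\frac{s_r}{b_r},\qquad\frac{s_i}{s_j},\qquad\frac{b_j}{b_i},\qquad\frac{b_js_j}{b_is_i}
\end{equation}
is at most $\epsilon$. The remaining labels are
$$p_{2i}=\epsilon^{-1/2}\,t_i\qquad\text{and}\qquad q_{2i}=t_i,$$
where $t=(t_1,\dots,t_{r-1})$ will be chosen after $\epsilon$, and so small that $|X|=O(b_1)$. We drop the subscript $X$. When $t=0$, the representation is the sum of the trivial lines $\Rb v_{2i}$ and the \emph{blocks}
$$V_i=\big(\sL\otimes\Span(u_{2i-1},u_{2i})\big)\oplus\Rb v_{2i-1}\cong\Rb^{4,3}.$$
Terms $o(\cdot)$ refer to $\epsilon\to0$, and are uniform in $\mu$.

\section{Total positivity in the top weight space}

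In this section, we show that $W_+$ splits into lines as soon as all the blocks are joined.

\begin{proposition}\label{prop: TP}
If $X$ is sufficiently small and all labels are positive, then for every $1\le j\le k-1$ the flow on $W_+$ has a dominated splitting whose first bundle $\Ec^j$ has rank $j$ and positive Pl\"ucker coordinates.
\end{proposition}

\begin{proof}
Let $\omega_m=p_mq_m$ and $c=a|_{W_+}-1$. By Proposition \ref{prop: family} and Lemma \ref{lem: parity}, the diagonal entries of $c$ are $O(|X|)$, the entries $c_{m,m+1}$ and $c_{m+1,m}$ are $\omega_m(P+O(|X|))$, and
$$c_{mn},\ c_{nm}=O(\omega_m\cdots\omega_{n-1})\quad\text{if }n\ge m+2.$$
Fix a large $T$ and let $\Delta=\diag(d_m)$, where $d_1=1$ and $d_{m+1}=d_m/(T\omega_m)$. If $N$ is the matrix with ones on the superdiagonal and zeros elsewhere, then
$$\Delta^{-1}c\Delta=\frac PT N+O(T^{-2})+O_T(|X|).$$
So, if $\Pi$ is any time $T$ map of $c$, then
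$$\Delta^{-1}\Pi\Delta=e^{\lambda N}+O(T^{-1})+O_T(|X|)\quad\text{for some }\lambda\in[\min P,\max P].$$
These matrices $e^{\lambda N}$ form a compact subset of the open semigroup of totally positive upper unipotent matrices \cite{lusztig}. Hence, for $T$ large and then $X$ small, $\Delta^{-1}\Pi\Delta$ has a Gauss decomposition whose diagonal factor is positive and whose upper factor is totally positive. Conjugation by $\Delta$ preserves both properties, so they hold for $\Pi$. The same argument, with $\Delta^{-1}$ in place of $\Delta$, shows that the lower factor of $\Pi$ is totally positive. Therefore all minors of $\Pi$ are positive, and (F2) applies.
\end{proof}

One of these gaps is already present before the blocks are joined.

\begin{lemma}\label{lem: upper}
If $\epsilon$ is small and $t=0$, then each $W_+\cap V_i$ has a dominated splitting into two lines, the first of which is spanned by a vector $y_i$ with positive coordinates. Moreover, $\bigoplus_i\Rb y_i$ dominates the sum of the second lines.
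\end{lemma}

\begin{proof}
On $W_+\cap V_i$ the generator is
\begin{equation}\label{eqn: top block}
1+s_iM\begin{pmatrix}1&0\\0&-1\end{pmatrix}+Ps_i^2+\frac{Pb_i^2}2\begin{pmatrix}1&1\\1&1\end{pmatrix}+O(b_1^3).
\end{equation}
Its off-diagonal entries $a_{12},a_{21}$ are positive by \eqref{eqn: scales}, so the first claim follows from (F2). The logarithmic derivative of the product of the coordinates of a positive solution is at least $\tr a+2\sqrt{a_{12}a_{21}}$. So the first exponent is at least $1+\overline P(s_i^2+b_i^2)-O(b_1^3)$. The exponents add up to $\overline{\tr a}$, so the second is at most $1+\overline Ps_i^2+O(b_1^3)$. Since $s_r^2+b_1^3=o(b_r^2)$, the second claim follows from (F3).
\end{proof}

\section{Margulis invariants of the blocks}

In this section $t=0$. We split the zero weight space of each block and prove the inequalities which drive the induction. Let
$$h_i=2s_iP\qquad\text{and}\qquad u_i^\pm=(u_{2i-1}\pm u_{2i})/\sqrt2.$$
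If $v$ is a unit timelike vector and $w\perp v$, let $w\wedge v$ be the infinitesimal boost which sends $v$ to $w$, and sends $u\perp v$ to $\ip{u,w}v$. By Proposition \ref{prop: family} and Lemma \ref{lem: parity}, the generator on $W_0\cap V_i$ is
\begin{equation}\label{eqn: zero block}
b_i\Big((Mu_i^++h_iu_i^-)\wedge v_{2i-1}+O(b_1^2)\Big).
\end{equation}
Since $b_1^2=o(h_i)$, it points strictly into the arc of null lines
\begin{equation}\label{eqn: arc}
\big\{\Rb(v_{2i-1}+w): w\in\Span(u_i^+,u_i^-),\ |w|=1,\ \ip{w,u_i^-}\ge0\big\}.
\end{equation}
By (F2), $W_0\cap V_i$ has a dominated splitting into three lines. The middle line is spanned by a parallel unit section $n_i$, whose sign is fixed in \eqref{eqn: n} below. Whenever the relevant label exists, we set
\begin{equation}\label{eqn: margulis}
f_i^-=\sqrt2\ip{\frac{\partial a}{\partial q_{2i-2}}v_{2i-2},\,n_i}\qquad\text{and}\qquad f_i^+=-\sqrt2\ip{\frac{\partial a}{\partial p_{2i}}v_{2i},\,n_i}.
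\end{equation}
Up to scale, their averages are the Margulis invariants of the cocycles which join $V_i$ to the two adjacent trivial lines.

\begin{proposition}\label{prop: block}
There are numbers $L_i=L_i(\mu)\ge\overline{h_i}$ with the following properties, for small $\epsilon$.
\begin{enumerate}
\item The first line in $W_0\cap V_i$ has exponent $(1+o(1))b_iL_i$, and $b_jL_j=o(b_iL_i)$ if $i<j$.
\item $\overline{f_i^\pm}\ge(1-o(1))L_i-2\overline{h_i}$ and $\overline{f_i^+}-\overline{f_i^-}=o(L_i)$.
\item If $i<j$, then $\overline{f_j^\pm}\le3L_i-\overline{h_j}/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first consider one block and suppress its index. The first and last lines are spanned by
$$\cosh Y\,v+\sinh Y\,u^++u^-\qquad\text{and}\qquad\cosh Z\,v-\sinh Z\,u^+-u^-$$
for some $C^1$ functions $Y$ and $Z$. By \eqref{eqn: zero block},
\begin{align*}
b^{-1}DY&=M-h\sinh Y+O(b_1^2)\cosh Y,\\
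-b^{-1}DZ&=M-h\sinh Z+O(b_1^2)\cosh Z,
\end{align*}
and the growth rates of these two sections are $(1+o(1))bh\cosh Y$ and $-(1+o(1))bh\cosh Z$. Evaluating the equations at extrema of $Y$ and $Z$ shows that $|Y|,|Z|=O(\log\frac1\epsilon)$. Write $Y=A+C$ and $Z=A-C$. Then
\begin{align}
b^{-1}DA&=-h\cosh A\sinh C+O(b_1^2)\cosh A\cosh C,\label{eqn: DA}\\
b^{-1}DC&=M-h\sinh A\cosh C+O(b_1^2)\cosh A\cosh C,\label{eqn: DC}
\end{align}
and the unit vector orthogonal to both null lines is
\begin{equation}\label{eqn: n}
n=\tanh A\,u^--\frac{\cosh C\,u^++\sinh C\,v}{\cosh A}.
\end{equation}
We define
\begin{gather*}
L=\int h\cosh A\cosh C\,d\mu,\qquad R=\int\frac{h\cosh C}{\cosh A}\,d\mu,\\
K=\int\frac{hC\sinh C}{\cosh A}\,d\mu,\qquad E=\int M\tanh A\,d\mu.
\end{gather*}
The exponents of the two null lines are opposite, and $\cosh Y+\cosh Z=2\cosh A\cosh C$. So the first exponent is $(1+o(1))bL$. Notice also that $b_1^2\log\frac1\epsilon=o(h)$. So the error terms in \eqref{eqn: DA} and \eqref{eqn: DC} have integral $o(L)$, even after multiplication by $|C|$.

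We multiply \eqref{eqn: DC} by $\tanh A$, integrate by parts, and use \eqref{eqn: DA} to obtain
\begin{equation}\label{eqn: E}
E=K+L-R+o(L).
\end{equation}
By Proposition \ref{prop: family}, the two vectors paired with $n$ in \eqref{eqn: margulis} are $(M+h)u_{2i-1}+O(b_1^2)$ and $(M-h)u_{2i}+O(b_1^2)$. Therefore
$$f^\pm=\ip{hu^++Mu^-,n}\mp\ip{Mu^++hu^-,n}+O(b_1^2)|n|.$$
Since $n$ is parallel, $\ip{av,n}=-D\ip{v,n}$ has integral zero. So, by \eqref{eqn: zero block}, the second term above has integral $O(b_1^2)\overline{|n|}$. Since $|n|\le3\cosh A\cosh C$, we conclude from \eqref{eqn: n} that
\begin{equation}\label{eqn: f}
\overline{f^\pm}=E-R+o(L).
\end{equation}
The inequality $2\cosh C-C\sinh C\le2$ gives $2R-K\le2\overline h$. With \eqref{eqn: E} it yields
\begin{equation}\label{eqn: lower}
E-R\ge(1-o(1))L-2\overline h,
\end{equation}
which proves (2). Since $K\ge0$, Equations \eqref{eqn: E} and \eqref{eqn: f} also give
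\begin{equation}\label{eqn: upper}
\overline{f^\pm}\le2E-(1-o(1))L.
\end{equation}

Now suppose that $i<j$. We multiply \eqref{eqn: DC} for block $i$ by $\tanh A_j$ and integrate by parts. By \eqref{eqn: DA}, $|D\tanh A_j|\le2b_jh_j\cosh C_j$, so
$$E_j\le(1+o(1))L_i+\frac{2b_j}{b_i}\max|C_i|\,L_j=(1+o(1))L_i+o(L_j).$$
Together with \eqref{eqn: upper} this proves (3). Together with \eqref{eqn: lower} it gives $L_j\le2L_i+3\overline{h_j}$. Since $b_j=o(b_i)$ and $b_j\overline{h_j}=o(b_i\overline{h_i})$, this completes the proof of (1).
\end{proof}

\section{Flags transverse to a block}\label{sec: flags}

We still assume that $t=0$. By Lemma \ref{lem: upper} and the previous section, the action of $\Gamma$ on each block $V_i$ is Borel Anosov. Let $\xi_i=(\xi_i^1,\xi_i^2,\xi_i^3)$ be its limit map.

\begin{proposition}\label{prop: block flag}
If $\epsilon$ is small, then each $V_i$ contains an isotropic flag $G_i^1\subset G_i^2\subset G_i^3$ which is transverse to every flag in the image of $\xi_i$.
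\end{proposition}

The limiting flag which we find as $\epsilon\to0$ is not strictly transverse to the limiting curves, so continuity alone does not suffice. We use the following separation lemma instead.

\begin{lemma}\label{lem: separation}
Let $\Pi$ be a maximal isotropic subspace of $\Rb^{p,q}$, where $p\ge q$. Let $\mathcal K$ be a compact set of null vectors, disjoint from $\Pi$, so that $\ip{y,y'}<0$ for all distinct $y,y'\in\mathcal K$. Then there exists $z\in\Pi$ with $\ip{z,y}<0$ for all $y\in\mathcal K$.
\end{lemma}

\begin{proof}
The convex hull of $\mathcal K$ is compact, and consists of $\mathcal K$ and of negative vectors. The form is non-negative on $\Pi^\perp$, and the null vectors of $\Pi^\perp$ lie in $\Pi$. So the hull misses $\Pi^\perp$. Hence some linear functional vanishes on $\Pi^\perp$ and is negative on the hull.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: block flag}]
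We suppress $i$, and write $u_1,u_2,v$ for the vertices in the block. It suffices to find the flag along a subsequence of any given sequence $\epsilon\to0$. We parametrize $\partial\mathbb H^2$ by $x\in\mathsf{PSO}(2)$. Recall that $\Phi\to\iota$ uniformly on this circle.

Consider a periodic orbit on which $M$ has positive integral $m$. By \eqref{eqn: top block} and \eqref{eqn: zero block}, the return maps on the two weight spaces are, up to a scalar,
$$1+s\big(m\diag(1,-1)+o(1)\big)\qquad\text{and}\qquad1+b\big(m\,u^+\wedge v+o(1)\big).$$
So their attracting lines converge to $\Rb u_1$ and $\Rb(v+u^+)$. The endpoints of the lifts of this orbit are dense, and the upper triangular group preserves $\Esf\otimes\Rb u_1$ and $W_++\Rb(v+u^+)$. Hence, for a dense set of $x$,
\begin{equation}\label{eqn: ends}
\xi^1(x^+)\to\iota(x)(\Esf\otimes\Rb u_1)\qquad\text{and}\qquad\xi^3(x^+)\to\iota(x)\big(W_++\Rb(v+u^+)\big),
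\end{equation}
where $W_+$ now denotes the top weight space of the block. An orbit on which $M$ has negative integral gives the same statement with $u_2$ and $-u^+$, on another dense set.

\medskip\noindent
{\bf Step 1: the $3$-plane.} We identify $\Span(\Esf+\Fsf,\Hsf)$ with $\mathbb C$ by $\Esf+\Fsf\mapsto1$ and $\Hsf\mapsto\qi$. We identify the positive part of the block with the quaternions by $\zeta\otimes u^+\mapsto\zeta$ and $\zeta\otimes u^-\mapsto\zeta\qj$. We identify the negative part with $\Span(1,\qj,\qk)$ by sending $(\Esf-\Fsf)\otimes u^+$, $(\Esf-\Fsf)\otimes u^-$ and $v$ to $1$, $\qj$ and $\qk$. Then $x$ acts on the positive part as left multiplication by a unit complex number $z$, and fixes the negative part.

An isotropic $3$-plane is the graph of a map $y\mapsto\alpha y\bar\beta$, for a pair of unit quaternions $(\alpha,\beta)$ which is unique up to sign. Two such planes are transverse exactly when they meet trivially, that is, when $\bar\alpha\alpha'y=y\bar\beta\beta'$ has no non-zero solution in $\Span(1,\qj,\qk)$. The space of quaternionic solutions is zero if $\bar\alpha\alpha'$ and $\bar\beta\beta'$ have different real parts, and otherwise has dimension at least two. So the planes are transverse if and only if
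$$\alpha\cdot\alpha'-\beta\cdot\beta'\ne0.$$
We regard this as a form of signature $(4,4)$ on pairs of quaternions.

The planes $\iota(x)(W_++\ell)$, with $\ell$ in the arc \eqref{eqn: arc}, correspond to the pairs $(zc,c)$ with $c=e^{\qj\theta}$ and $|\theta|\le\pi/4$. The ends of the arc correspond to $c_\pm=e^{\pm\qj\pi/4}$. Hence $\xi^3$ lifts to a closed curve $\mathcal K$ of pairs within $o(1)$ of this annulus. Distinct points of $\mathcal K$ have non-zero product. The sign is constant, since the space of pairs of distinct points on a circle is connected. It is negative by \eqref{eqn: ends}, since $(zc_+,c_+)$ and $(z'c_+,c_+)$ have product $z\cdot z'-1$.

The maximal isotropic subspace $\{(\qj\beta,\beta)\}$ misses the annulus. So Lemma \ref{lem: separation} gives a unit quaternion $\beta_\epsilon$ such that $(\qj\beta_\epsilon,\beta_\epsilon)$ has negative product with all of $\mathcal K$. Let $G^3$ be the corresponding plane. It is transverse to every $\xi^3(x^+)$.

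Let $\beta_0=x_0+x_1\qi+x_2\qj+x_3\qk$ be a limit of $\beta_\epsilon$. By \eqref{eqn: ends}, $(\qj\beta_0)\cdot(zc_\pm)\le\beta_0\cdot c_\pm$ for every unit complex number $z$. Maximizing over $z$ gives
$$\sqrt{(x_2\mp x_0)^2+(x_3\mp x_1)^2}\le x_0\pm x_2$$
for both choices of sign. Squaring and adding gives $x_1=x_3=0$, and then $x_2=0$ and $x_0=1$. So $G^3$ converges to the graph $G_0^3$ of $y\mapsto\qj y$.

\medskip\noindent
{\bf Step 2: the line.} The vectors $\Phi(x)(\Esf\otimes y_i(x))$ form a closed curve of null vectors lifting $\xi^1$. As in Step 1, distinct points on it have negative product. It misses $G^3$, since $\xi^3(x^+)\cap G^3=0$. Lemma \ref{lem: separation} gives a line $G^1\subset G^3$ which is transverse to every $\xi^1(x^+)$. Pass to a subsequence so that the vector given by the lemma, normalized, converges to $z_1\otimes u_1+z_2\otimes u_2+\lambda v\in G_0^3$. By \eqref{eqn: ends}, $(z_m,\Ad(x)\Esf)\le0$ for all $x$ and $m=1,2$, so $(z_m,z_m)\le0$. The limit vector is null, so $\lambda=0$. Thus $G^1$ converges to a line in $G_0^2=G_0^3\cap v^\perp$.

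\medskip\noindent
{\bf Step 3: the $2$-plane.} We may now choose $G^2$ between $G^1$ and $G^3$ so that it converges to $G_0^2$. The planes $\xi^2(x^+)$ converge uniformly to the graphs of $y\mapsto zy$ over $\Span(1,\qj)$, and $G_0^2$ is the graph of $y\mapsto\qj y$ over the same space. The pairing between these graphs has determinant $1+(\mathrm{Re}\,z)^2>0$. So $G^2$ is transverse to every $\xi^2(x^+)$ when $\epsilon$ is small.
\end{proof}

\section{Joining the blocks}

In this section, we prove Theorem \ref{thm: surface}. We fix $\epsilon$ small enough for the previous sections and for \eqref{eqn: open conditions} below. When $t=0$, Lemma \ref{lem: upper} and Proposition \ref{prop: block} show that $\rho$ is $P_l$-Anosov for $l=r$ and for $2r\le l\le3r$. The planes
$$G^r=\bigoplus_iG_i^1,\qquad G^{2r}=\bigoplus_iG_i^2,\qquad G^{2r+j}=G^{2r}+G_1^3+\dots+G_j^3\quad(1\le j\le r)$$
are transverse to the corresponding limit planes, because the latter are the analogous sums of the $\xi_i^m$. Both statements persist for small $t$. It remains to treat the other levels below $2r$, and the levels $3r<l\le4r-1$.

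\subsection{The top weight space}

\begin{lemma}\label{lem: top flag}
There is a complete flag in $G^{2r}$, containing $G^r$, with the following property. If all $t_i$ are positive and sufficiently small, then $\rho$ is $P_l$-Anosov and $G^l$ is transverse to the image of $\xi^l$ for every $l\le2r$.
\end{lemma}

\begin{proof}
The Anosov property follows from Proposition \ref{prop: TP}. Choose $g_i\in G_i^1$ and $g_i'\in G_i^2$ so that, at $t=0$, the vector $g_i$ pairs positively with $\Phi(x)y_i(x)$, and $g_i\wedge g_i'$ pairs positively with $\Phi(x)(u_{2i-1}\wedge u_{2i})$. This is possible for all $x\in\mathsf{PSO}(2)$ at once, since the pairings never vanish. Take a flag in $\Rb^r$ whose Pl\"ucker coordinates are all positive. Using the basis $(g_i)$, it defines $G^j$ for $j<r$. Using the basis $((-1)^{r-i}g_i')$ of $G^{2r}/G^r$, it defines $G^{r+j}$.

Suppose that transversality fails at some level along a sequence $t\to0$. Then, at $t=0$ and for some $x$, the plane $G^l$ is not transverse to $\Phi(x)\Ec$, where $\Ec\subset W_+$ is a limit of the planes $\Ec^l$. The Pl\"ucker coordinates of $\Ec$ are non-negative. Moreover, $\Ec$ is contained in $\bigoplus\Rb y_i(x)$ if $l=j<r$, and contains it if $l=r+j$. So the Pl\"ucker vector of $\Ec$ has the form
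$$\sum_{|I|=j}c_I\,\zeta_1^I\wedge\dots\wedge\zeta_r^I,\qquad c_I\ge0.$$
Here, if $l=j$, then $\zeta_i^I$ is $y_i$ for $i\in I$ and is omitted otherwise. If $l=r+j$, then $\zeta_i^I$ is $u_{2i-1}\wedge u_{2i}$ for $i\in I$ and is $y_i$ otherwise. By construction, the Pl\"ucker vector of $G^l$ has the same form, with $g_i$ and $g_i\wedge g_i'$ as factors and with strictly positive coefficients. The blocks are orthogonal, so terms with different $I$ pair to zero, while terms with the same $I$ pair positively. This is a contradiction.
\end{proof}

\subsection{The zero weight space}
We now choose $t_1,t_2,\dots,t_{r-1}$ in turn. If $t_{i-1}=t_i=0$, then $V_i$ is still a summand, and $n_i$ and $f_i^\pm$ are defined and depend continuously on $t$. We take every $t_j$ small enough that Lemma \ref{lem: top flag} applies and that these functions differ from their values at $t=0$ by less than $\epsilon s_1$. This difference is $o(\overline{h_i})$. Let
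$$V_{\le j}=V_1+\dots+V_j+\Span(v_2,v_4,\dots,v_{2j-2}).$$

\begin{proposition}\label{prop: induction}
For each $1\le j\le r$ there exist such $t_1,\dots,t_{j-1}>0$ so that, if $t_j=\dots=t_{r-1}=0$, then:
\begin{enumerate}
\item $W_0$ has a dominated splitting into $r+j-1$ lines, a middle bundle, and $r+j-1$ further lines. The middle bundle has a parallel orthonormal basis
$$m_j,\quad n_{j+1},\dots,n_r,\quad v_{2j},v_{2j+2},\dots,v_{2r-2},\qquad\text{with }m_j\in V_{\le j}.$$
\item The flag extends to isotropic planes $G^l$, $l\le3r+j-1$, which are transverse to the image of $\xi^l$ for $l\ge2r$. The last is the sum of $G_{j+1}^3,\dots,G_r^3$ and a maximal isotropic subspace of $V_{\le j}$.
\item If $j<r$, then $F_j=-\sqrt2\ip{\frac{\partial a}{\partial p_{2j}}v_{2j},m_j}$ satisfies $\overline{F_j}\ge L_j/3-8\overline{h_j}$ for every $\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
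The case $j=1$ holds with $m_1=n_1$, by Proposition \ref{prop: block}. Assume that the statement holds for some $j<r$. We write
$$W=\epsilon^{-1/2}F_j,\qquad f=f_{j+1}^-,\qquad f'=f_{j+1}^+,\qquad h=h_{j+1},\qquad g=f+2h,$$
and take $f'=f$ if $j+1=r$. Let $\eta=1/100$.

\medskip\noindent
{\bf Step 1: an invariant arc.} By (3) and $h_j=\epsilon h$, we have $\overline W\ge\epsilon^{-1/2}L_j/3-8\epsilon^{1/2}\overline h$. Proposition \ref{prop: block} gives
$$\overline f+\overline h/3\le3L_j,\qquad\overline g\ge(1-o(1))L_{j+1},\qquad\overline{f'}-\overline f=o(L_{j+1}).$$
So, if $\epsilon$ was chosen small enough, the $\mu$-averages always satisfy the open conditions
\begin{equation}\label{eqn: open conditions}
h>0,\qquad|f'-f|<\eta g,\qquad W>-\eta h/8,\qquad\eta W>f+h/4.
\end{equation}
By (F3), after altering $W$, $f$, $f'$ and $h$ by derivatives of $C^1$ functions, we may assume that \eqref{eqn: open conditions} holds pointwise. It follows that $W\ge f$. If $f\ge-h/8$, then $\eta W>|f|$. Otherwise $f<0$ and $W>-\eta|f|$. So the vector $(W,f)$ is non-zero, and its argument lies in the interior of
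$$I=[-\pi/2-\eta,\ \eta].$$

We now turn on $t_j$. Terms $O(t_j)$ below may depend on all earlier choices. By Lemma \ref{lem: diagonalize}, the splitting in (1) persists and may be straightened by a change of frame $1+O(t_j)$. By Lemma \ref{lem: parity}, the later blocks and trivial lines remain summands, and every non-zero entry of $\partial a/\partial t_j$ at $t_j=0$ involves $v=v_{2j}$. So only the span of $e_1=-m_j$, $e_2=n_{j+1}$ and $v$ is affected in the middle bundle, and there the generator is
\begin{equation}\label{eqn: reduced}
\frac{t_j}{\sqrt2}\Big((We_1+fe_2)\wedge v+O(t_j)\Big).
\end{equation}
Here the alteration of $W$ and $f$ is realized by a further change of frame $1+O(t_j)$. A null line $\Rb(v+\cos\varphi\,e_1+\sin\varphi\,e_2)$ moves according to
\begin{equation}\label{eqn: angle}
D\varphi=\frac{t_j}{\sqrt2}\big(f\cos\varphi-W\sin\varphi+O(t_j)\big).
\end{equation}
For small $t_j$ this points strictly into $I$. By (F2), the three-dimensional bundle has a dominated splitting into lines, and the first has angle $\varphi\in I$. Reversing time, we see that the last is $\Rb(v-\cos\psi\,e_1-\sin\psi\,e_2)$ with $\psi\in I$. Let $m_{j+1}$ be the unit section of the middle line whose $e_2$-coordinate is
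$$N=\frac{\cos\varphi+\cos\psi}{1+\cos(\varphi-\psi)}.$$
This proves (1).

\medskip\noindent
{\bf Step 2: the flag.} Let $G=G^{3r+j-1}$, and let $\xi=\xi^{3r+j-1}(x^+)$ be the limit plane at $t_j=0$. Transversality gives an isometry
$$G^\perp/G\cong G^\perp\cap\xi^\perp\cong\xi^\perp/\xi,$$
which respects the decomposition of $V$ into $V_{\le j}$, the later blocks and the trivial lines. Each of these summands contributes one line to $G^\perp/G$. So the vectors corresponding to $\Phi(x)e_1$, $\Phi(x)e_2$ and $v$ are independent of $x$, since each is a continuously varying unit vector in a fixed line. Define $G^{3r+j}$ by adding to $G$ the null line with angle $3\pi/4\notin I$ in this basis.

Distinct null lines in $\Rb^{2,1}$ are not orthogonal. So $G^{3r+j}$ is transverse to the compact family of planes obtained by adding to some $\xi$ a null line with angle in $I$. The new limit planes $\xi^{3r+j}$ lie within $O(t_j)$ of this family. Transversality at the earlier levels is open, so (2) holds for small $t_j$.

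\medskip\noindent
{\bf Step 3: the inequality.} Suppose that $j+1<r$. At $t_j=0$ the vector $(\partial a/\partial p_{2j+2})v_{2j+2}$ lies in $V_{j+1}$. So $F_{j+1}$ is $N$ times the unaltered $f'$, up to $O(t_j)$. Since $DN=O(t_j)$, integration by parts shows that the alteration of $f'$ changes the average by $O(t_j)$. Hence
$$\overline{F_{j+1}}=\overline{f'N}+O(t_j).$$
For $\varphi,\psi\in I$ we have $\cos\varphi,\cos\psi\ge-\eta$ and $1-2\eta\le1+\cos(\varphi-\psi)\le2$. It follows that
$$|N|\le3\qquad\text{and}\qquad N\ge\tfrac12\cos^2\varphi-3\eta.$$
We also have $\sin\varphi\cos\varphi\le\eta$ on $I$. Since $D\cos\varphi$ has integral zero, \eqref{eqn: angle} gives
$$\int W\sin^2\varphi\,d\mu=\int f\sin\varphi\cos\varphi\,d\mu+O(t_j)\le\eta\overline g+\overline h+O(t_j).$$
Since $W\ge g-2h$, we obtain $\int g\sin^2\varphi\,d\mu\le\eta\overline g+3\overline h+O(t_j)$. Finally, $f'N\ge gN-6h-3\eta g$, so
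$$\overline{F_{j+1}}\ge\Big(\frac12-7\eta\Big)\overline g-\frac{15}2\overline h-O(t_j)\ge\frac13L_{j+1}-8\overline h$$
when $t_j$ is small. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: surface}]
Take $j=r$ in Proposition \ref{prop: induction}. Then $W_0$ splits into lines, so $\rho$ is $P_l$-Anosov and $G^l$ is transverse to the image of $\xi^l$ for $2r\le l\le4r-1$. All $t_i$ are positive, so Lemma \ref{lem: top flag} gives the same conclusion for $l\le2r$.
\end{proof}

\section{Free products}

In this section, we prove Theorem \ref{thm: free product}. We use the following case of the main theorem of \cite{DK}.

\begin{theorem}[Dey--Kapovich]\label{thm: DK}
Let $\mathcal A$ and $\mathcal B$ be compact subsets of the full flag manifold of $\Gsf$ with non-empty interiors, so that every flag in $\mathcal A$ is transverse to every flag in $\mathcal B$. Let $\Gamma_A$ and $\Gamma_B$ be Borel Anosov subgroups of $\Gsf$. Suppose that $\alpha(\mathcal B)\subset\mathrm{int}(\mathcal A)$ and $\beta(\mathcal A)\subset\mathrm{int}(\mathcal B)$ for all non-trivial $\alpha\in\Gamma_A$ and $\beta\in\Gamma_B$. Then $\ip{\Gamma_A,\Gamma_B}$ is Borel Anosov and is naturally isomorphic to $\Gamma_A*\Gamma_B$.
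\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: free product}]
Let $\rho$ be given by Theorem \ref{thm: surface}. It is faithful, since $\Gamma$ is torsion-free. Let $\Lambda$ be its limit set in the full flag manifold of $\Gsf$. The set $\Omega$ of flags transverse to all of $\Lambda$ is open and non-empty. For $\gamma\ne1$, the flags $G$ which are not transverse to $\rho(\gamma)G$ form an analytic subset. It is proper, since it misses the points of $\Lambda$ which are not fixed by $\rho(\gamma)$. By Baire's theorem, some $G\in\Omega$ is transverse to $\rho(\gamma)G$ for every $\gamma\ne1$.

Choose mutually transverse compact neighborhoods $\mathcal A$ of $\Lambda$ and $\mathcal B$ of $G$. The limit map is strongly dynamics preserving, so $\rho(\gamma)\mathcal B\subset\mathrm{int}(\mathcal A)$ for all but finitely many $\gamma$. We shrink $\mathcal B$ and add to $\mathcal A$ small neighborhoods of the finitely many remaining flags $\rho(\gamma)G$ with $\gamma\ne1$. The inclusion then holds for all $\gamma\ne1$, and the two sets are still transverse. Let $\beta\in\Gsf$ be loxodromic, with attracting and repelling flags in $\mathrm{int}(\mathcal B)$. For large $n$, Theorem \ref{thm: DK} applies to $\rho(\Gamma)$ and $\ip{\beta^n}$.

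It remains to arrange Zariski density. Fix $\gamma\ne1$. Then $\rho(\gamma)^2$ has distinct positive eigenvalues, and its logarithm $Y$ lies in the Lie algebra of the Zariski closure of $\rho(\Gamma)$. The adjoint orbit of $Y$ spans the Lie algebra of $\Gsf$. So, for a generic split maximal torus, every root component of $Y$ is non-zero. We choose $\beta$ in such a torus, and so that its powers are Zariski dense in the torus. Then the Lie algebra of the Zariski closure of $\ip{\rho(\Gamma),\beta^n}$ contains every root space.
\end{proof}

\appendix

\section{Constructing the deformations}\label{app}

In this appendix, we prove Proposition \ref{prop: family}. We realize $\Sigma$ as the orientation cover of a closed non-orientable hyperbolic surface $\widehat\Gamma\backslash\mathbb H^2$, where $\widehat\Gamma\subset\PGL(2,\Rb)$. Then $\Gamma=\widehat\Gamma\cap\PSL(2,\Rb)$ and $\Usf=\widehat\Gamma\backslash\PGL(2,\Rb)$. We construct representations of $\widehat\Gamma$ and frames on $\PGL(2,\Rb)$, and then restrict them. Non-orientability is used only to make an obstruction vanish.

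\subsection*{Correcting frames}
Let $\chi$ be a smooth compactly supported function on $\PGL(2,\Rb)$ whose $\widehat\Gamma$-translates sum to $1$. Let $\rho_X$ be a smooth family of orthogonal representations. Suppose that $\Phi'_X$ is a smooth family of $C^1$ maps into the orthogonal group which is equivariant up to $O(|X|^n)$, for some $n\ge1$. Set
$$\Psi(x)=\sum_{\gamma}\chi(\gamma^{-1}x)\rho_X(\gamma)\Phi'_X(\gamma^{-1}x)\qquad\text{and}\qquad\Phi_X=\Psi(\Psi^*\Psi)^{-1/2},$$
where $*$ is the adjoint for the form. For small $X$ this is a frame, and $\Phi_X=\Phi_X'+O(|X|^n)$ in $C^1$ on compact sets.

\subsection*{A Fuchsian path}
The non-orientable surface contains at least three disjoint one-sided geodesics, whose lengths may be varied independently. Choose a tangent vector to its Teichm\"uller space which increases one of these lengths and decreases another. This Teichm\"uller space is the fixed set of an isometric involution of the Teichm\"uller space of $\Sigma$, so it contains the Weil--Petersson geodesic in that direction. We obtain a smooth path $j_\tau:\widehat\Gamma\to\PGL(2,\Rb)$ starting at the inclusion.

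Wolf's formula \cite[Theorem 1.1]{wolf} expresses the second derivative at $\tau=0$ of the length $\ell_\gamma(\tau)$ of any closed geodesic as a non-negative term plus
$$\int_\gamma-2(\Delta-2)^{-1}|\phi|^2\,ds,$$
where $|\phi|$ is the pointwise norm of the non-zero quadratic differential tangent to the path. The integrand is positive on $\Sigma$ by the maximum principle. So there exists $c>0$ with $\ell_\gamma''(0)\ge c\,\ell_\gamma(0)$ for all $\gamma$.

We correct the constant family $\Ad$ to a family of frames for $\Ad\circ j_\tau$, and apply Lemma \ref{lem: diagonalize} to the splitting $\Rb\Esf\oplus\Rb\Hsf\oplus\Rb\Fsf$. This gives frames with generators
\begin{equation}\label{eqn: fuchsian}
\big(1+\tau M+\tau^2P+O(\tau^3)\big)\ad(\Hsf/2).
\end{equation}
The scalar factor integrates to $\ell_\gamma(\tau)$ over the periodic orbit of $\gamma$. So the periods of $M$ take both signs. Periodic measures are dense among invariant measures \cite{sigmund}, so $\overline P\ge c/2$ for every $\mu$. By (F3), after multiplying the frames by $\exp(\tau^2g\ad\Hsf)$ for a suitable function $g$, we may assume that $P>0$. We write
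$$j_\tau(\gamma)=\exp\big(\tau w_1(\gamma)+\tau^2w_2(\gamma)+O(\tau^3)\big)\gamma,$$
and we write the frames as $\Ad$ of $\exp\big(\tau z_1(x)+\tau^2z_2(x)+O(\tau^3)\big)x$.

\subsection*{Transplanting the path}
Let $\gL=\mathfrak{so}(V)$. We regard $X=(S,B)$ as the $\PGL(2,\Rb)$-equivariant linear map $\sL\to\gL$ given by
$$X(y)(w\otimes u,\ v)=\big([y,w]\otimes Su+2y\otimes Bv,\ \ 2(w,y)B^Tu\big).$$
Using the identity $[[y,y'],w]=4\big((w,y')y-(w,y)y'\big)$, one computes that
\begin{equation}\label{eqn: bracket}
[X(y),X(y')]=Y([y,y']),\qquad\text{where}\quad Y=(S^2+BB^T,\ 2SB).
\end{equation}
Define
\begin{align*}
\rho'_X(\gamma)&=\exp\big(X(w_1(\gamma))+Y(w_2(\gamma))\big)\iota(\gamma),\\
\Phi'_X(x)&=\exp\big(X(z_1(x))+Y(z_2(x))\big)\iota(x).
\end{align*}
To second order, the product of two exponentials and the logarithmic derivative of an exponential involve only a single bracket of first order terms. So, by \eqref{eqn: bracket}, the identities satisfied by the Fuchsian path modulo $\tau^3$ carry over, with $\tau$ replaced by $X$ and $\tau^2$ replaced by $Y$. Thus, up to $O(|X|^3)$, the map $\rho_X'$ is a homomorphism, $\Phi'_X$ is equivariant, and by \eqref{eqn: fuchsian} its generator is
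\begin{equation}\label{eqn: jet}
\tfrac12\big(d\iota(\Hsf)+M\,X(\Hsf)+P\,Y(\Hsf)\big).
\end{equation}
This preserves the weight spaces, and restricts to the expressions in parts (3) and (4) of Proposition \ref{prop: family}.

We next correct $\rho_X'$ to a representation. Take the standard one-relator presentation of $\widehat\Gamma$. As in \cite{goldman}, the cokernel of the derivative of the relator map at $\iota$ is $H^2(\widehat\Gamma,\gL)$. By Poincar\'e duality, it is dual to the subspace of $\gL$ on which $\widehat\Gamma$ acts by the orientation character. The vectors fixed by $\Gamma$ form $\mathfrak{so}(k)\oplus\mathfrak{so}(k-1)$, and all of $\widehat\Gamma$ fixes them. So the cokernel vanishes. Choose an $\Osf(k)\times\Osf(k-1)$-invariant complement to the kernel of the derivative. By the implicit function theorem, there is a unique small correction of the images of the generators, in this complement, which satisfies the relation. It gives a smooth equivariant family of representations $\rho_X=\rho_X'+O(|X|^3)$.

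Finally, we correct $\Phi_X'$ to a frame for $\rho_X$, and apply Lemma \ref{lem: diagonalize} with $a=\frac12d\iota(\Hsf)$ and the splitting $W_+\oplus W_0\oplus W_-$. Since \eqref{eqn: jet} is already block diagonal, this changes the generator only by $O(|X|^3)$. Each step is smooth and equivariant in $X$, which completes the proof of Proposition \ref{prop: family}.\qed

\end{document}
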